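\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bT}{\mathbb T}
\newcommand{\mO}{\mathcal O}
\newcommand{\mV}{\mathcal V}
\newcommand{\mB}{\mathcal B}
\newcommand{\mE}{\mathcal E}
\newcommand{\mf}{\mathfrak}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\prim}{\mathrm{prim}}
\newcommand{\fin}{\mathrm{fin}}

\title[Minimal representations and Manin's conjecture]{Minimal representations and Manin's conjecture for linear sections of exceptional cones}
\author{Claude}
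\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $X$ be a smooth Fano variety over $\Q$ whose geometric Picard group is generated by a very ample bundle $\mO(1)$, and let $\mO(r)$ be the anticanonical bundle. Manin's conjecture \cite{FMT}, as refined by Peyre \cite{Pe}, predicts that outside a thin set $X$ has asymptotically $cB^r$ rational points of height at most $B$. Here $c$ is a product of local densities, and the points should be equidistributed in $X(\A)$. In large dimension there are two main methods of proof. If a group acts on $X$ with an open orbit, one can use harmonic analysis, as in \cite{FMT,GO}. If $X$ is a complete intersection in projective space, one can use the circle method, which relies on the additive structure of $\Z^n$.

For example, a smooth intersection of $R$ quadrics in $\bP^{n-1}$ is a linear section of the cone of symmetric matrices of rank one. The exponential sum over this cone is a theta series, governed by the classical Fourier transform. The asymptotic formula was proved by Birch \cite{Bi} for $n\ge 2R(R+1)+R$ and by Rydin Myerson \cite{RM} for $n\ge 9R$. Recently Kim and Yeon \cite{KY} reached $n\ge 4R+1$, the range suggested by square-root cancellation.

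Many other Fano varieties are linear sections of homogeneous varieties, and in general neither method reaches them. Consider the Cayley plane, which is the projectivization of the cone $\Omega$ of rank-one elements in the exceptional Jordan algebra. A few hyperplanes destroy its homogeneity, and it is far from a complete intersection, being cut out by $27$ quadrics in codimension $10$. To run the circle method one must bound exponential sums over the integral points of $\Omega$. These points do not form a group, so a substitute for the Fourier transform is needed.

We take this substitute from the work of Gan and Gurevich \cite{GG}. Over a $p$-adic field, functions on $\Omega$ carry the minimal representation of $E_7$ \cite{Sa}. Gan and Gurevich show that a Weyl element acts on them as a Fourier transform on the cone. They also show that the germ of the transform at the vertex is a multiple of the integral of the function, plus a vector in the minimal representation of $E_6$. We use this hidden symmetry in its global form, due to Ginzburg, Rallis and Soudry \cite{GRS}; the $p$-adic kernel itself is not needed. An exponential sum over the cone becomes a value of an automorphic form on a larger group. Its size is then controlled by reduction theory, and the one-dimensional part of the germ gives the main term.

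Our purpose is to prove the Manin--Peyre conjecture for all smooth linear sections, of codimension $R$ in the following ranges, of three split homogeneous varieties $X_0$. The table also lists the index $\iota$ of $X_0$.
\[
\begin{array}{c|l|c|c|c}
 & X_0 & \dim X_0 & \iota & \text{range}\\ \hline
\mathrm{I} & \text{Cayley plane } E_6/P_1\subset\bP^{26} & 16 & 12 & R\le 5\\
\mathrm{II} & \text{spinor variety } D_6/P_6\subset\bP^{31} & 15 & 10 & R\le 3\\
\mathrm{III} & \text{Freudenthal variety } E_7/P_7\subset\bP^{55} & 27 & 18 & R\le 7
\end{array}
\]
Theorem \ref{main} and Corollary \ref{manin} say that such a section has asymptotically $cB^{\iota-R}$ rational points of height at most $B$, with Peyre's constant $c$, and that they are equidistributed. No thin set has to be removed. For smooth weights the error term saves a power of $B$. When $R=1$ in case I, the section is a flag variety of a form of $F_4$ and is covered by \cite{FMT}. For $R\ge2$ we know of no earlier asymptotic formula in any of the three cases. At the top of the ranges, the sections depend on at least $32$, $21$ and $210$ parameters modulo the automorphisms of $X_0$.

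In case I our range is the whole range $R<\iota/2$ allowed by square-root cancellation, and the statement is false for $R=6$. In cases II and III we stop one step short of that range. For $R=6,4,8$ respectively we obtain only the upper bound $O(B^{\iota-R+\eps})$.

The minor arcs are bounded by a moment of a height function on $G(\R)/G(\Z)$, where $G$ has type $E_7$ or $E_8$. We claim no novelty for this strategy. Such moments were introduced by Eskin, Margulis and Mozes \cite{EMM}, extended to other groups in \cite{EM}, and applied to quadratic theta sums in \cite{BGHM}. The theorem of \cite{KY} is the closest earlier result to ours. The new points are the circle method on these cones and a sharp moment bound along the subgroup attached to the linear section. That bound rests on an inequality for pairs of points, in the spirit of the repulsion principle of \cite{RM}, which we derive from the Bruhat decomposition.

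The paper is arranged as follows. Section \ref{sec:prep} introduces the cones, the heights and the measures. Section \ref{sec:theta} expresses the exponential sums through the minimal theta function. Section \ref{sec:moment} proves the moment bound, and Section \ref{sec:main} the main theorem. Section \ref{sec:error} treats the error term, and Section \ref{sec:critical} the first codimension beyond our range.

\section{Preparation}\label{sec:prep}

\subsection{The cone $\Omega$}
Let $G$ be the simply connected Chevalley group of type $E_\ell$, $\ell\in\{7,8\}$, with Lie algebra $\mf g$, and put $\Gamma=G(\Z)$. We number the simple roots $\alpha_i$ and fundamental weights $\omega_i$ as in Bourbaki, put $\rho=\sum\omega_i$, and write $i\sim j$ for adjacent nodes. The Cartan subalgebra is identified with its dual by the invariant form with $(\alpha_i,\alpha_i)=2$. In each case we fix a node $k$, put $\omega=\omega_k$, and define constants as follows.
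\[
\begin{array}{c|c|c|c|c|c}
 & G & k & n=2(\omega,\omega) & s & \kappa=s(\omega,\omega)\\ \hline
\mathrm{I} & E_7 & 7 & 3 & 4 & 6\\
\mathrm{II} & E_7 & 1 & 4 & 3 & 6\\
\mathrm{III} & E_8 & 8 & 4 & 5 & 10
\end{array}
\]
Let $\mf g_j$ be the eigenspaces of $\operatorname{ad}\omega$, and let $P=MU$ be the parabolic subgroup with $\operatorname{Lie}U=\mf g_1\oplus\mf g_2$. Put $V=\mf g_1$ and $V^*=\mf g_{-1}$. The Chevalley basis gives dual lattices $V(\Z)$ and $V^*(\Z)$, and Euclidean norms.

In cases II and III, $\mf g_2$ is spanned by the highest root vector $e_0$. We write the elements of $U$ as
\[
u=u(\beta,z)=\exp(\beta+ze_0),\qquad \beta=\beta(u)\in V.
\]
In case I we have $\mf g_2=0$, and the variable $z$ and all integrals over it are to be omitted.

Let $\Omega\subset V^*\setminus\{0\}$ be the $M$-orbit of a root vector. Its image in $\bP(V^*)$ is the variety $X_0$ of the introduction. We use the following classical facts; see \cite{LM}. The invariants of $[M,M]$ on $V$ are generated by one form $\Delta$ of degree $n$. The hypersurface $\Delta=0$ is the projective dual of $X_0$. Its singular locus has codimension $10$, $7$, $11$ in $V$ in the three cases.

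\subsection{Linear sections}
For a subspace $L\subset V$ of dimension $R\ge1$ put
\[
\Omega_L=\Omega\cap L^\perp,\qquad X=X_0\cap\bP(L^\perp),\qquad D=R+2\dim\mf g_2 .
\]
We call the section \emph{smooth} if the intersection is transverse. From the tables,
\begin{equation}\label{numerology}
\iota-R=2\kappa-D,
\end{equation}
and the ranges in the introduction are exactly those where $D<\kappa$.

\begin{Lem}\label{smooth}
Let $D\le\kappa$. The section is smooth if and only if the form $\Delta|_L$ is nonsingular.
\end{Lem}

\begin{proof}
We work over $\C$. If the section is not smooth, some nonzero $\beta\in L$ is tangent to $X_0$ at a point $[x]\in X$. By biduality $\Delta(\beta)=0$ and $d\Delta_\beta\in\C x\subset L^\perp$. So $\Delta|_L$ is singular.

Conversely, the $L$ with $\Delta|_L$ singular form the zero locus $\mathcal D$ of a discriminant in the Grassmannian. Every component of $\mathcal D$ has codimension at most one. Since $R\le 6,4,8$, the $L$ containing a nonzero singular point of $\Delta$ form a subset of codimension at least two. Hence a dense subset of $\mathcal D$ consists of subspaces $L$ containing a point $\beta$ with $\Delta(\beta)=0$ and $0\ne d\Delta_\beta\in L^\perp$. For these, $\beta$ is tangent to $X_0$ at $[d\Delta_\beta]\in X$, so the section is not smooth. Non-transversality is a closed condition, so the same holds on all of $\mathcal D$.
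\end{proof}

From now on $L$ is defined over $\Q$, the section is smooth, and $D\le\kappa$. Implied constants may depend on $L$, on the test functions, and on the fixed auxiliary parameters.

\subsection{Heights}
Let $K\subset G(\R)$ be the maximal compact subgroup fixed by the Chevalley involution. Let $\mV_i$ be the $i$-th fundamental representation. We equip it with an admissible lattice, a primitive highest weight vector $v_i$, and a $K$-invariant Euclidean norm with $\|v_i\|=1$ and orthogonal weight spaces. Define
\[
h_i(g)=\max_{\gamma\in\Gamma}\|g\gamma v_i\|^{-1},\qquad H(g)=\max_i h_i(g)^{s_i},\qquad s_i=\frac{(\omega_4,\omega_4)}{(\omega_i,\omega_4)} .
\]
Let $m_i$ be the coefficients of the highest root. Explicitly,
\[
\begin{array}{lll}
E_7: & (s_i)=(3,2,\frac32,1,\frac43,2,4), & (m_i)=(2,2,3,4,3,2,1),\\[2pt]
E_8: & (s_i)=(3,2,\frac32,1,\frac54,\frac53,\frac52,5), & (m_i)=(2,3,4,6,5,4,3,2).
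\end{array}
\]
The numbers $(\omega_i,\omega)$ are $1,\frac32,2,3,\frac52,2,\frac32$ in case I, and equal $m_i$ in cases II and III. One reads off that $s_k=s$ and
\begin{equation}\label{table}
s_i(\omega_i,\omega)\le\kappa-\tfrac32\ \ (i\ne k),\qquad s_im_i\le\kappa,\qquad \sum_{j\sim i}\frac{s_i}{2s_j}\le1 .
\end{equation}

By reduction theory, each coset in $G(\R)/\Gamma$ has a \emph{reduced} representative $g\in K\exp(-Y)\mathcal N$. Here $Y$ lies in the Cartan subalgebra with $\alpha_j(Y)\ge -O(1)$ for all $j$, and $\mathcal N$ is a fixed compact subset of the maximal unipotent subgroup.

\begin{Lem}\label{reduction}
Let $g$ be reduced. Then $\|gv_i\|^{-1}=e^{\omega_i(Y)}\asymp h_i(g)$, and every $v\in\Gamma v_i$ other than $\pm v_i$ satisfies
\[
\|gv\|^{-1}\ll\prod_{j\sim i}h_j(g)^{1/2}.
\]
\end{Lem}

\begin{proof}
Let $\mu$ be a minimal weight occurring in $v$. As $v$ is primitive, $\mu\neq\omega_i$, so $\omega_i-\alpha_i-\mu$ is a sum of simple roots. The $\mu$-component of $v$ is integral and is unchanged by $\mathcal N$. Hence $\|gv\|^{-1}\ll e^{\mu(Y)}\ll e^{(\omega_i-\alpha_i)(Y)}$. This is $\ll e^{\omega_i(Y)}$, which proves the first claim. It is also $\ll e^{(\omega_i-\alpha_i/2)(Y)}$, and $\omega_i-\alpha_i/2=\frac12\sum_{j\sim i}\omega_j$.
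\end{proof}

Throughout we write $a_t=\exp(t\omega)$ and $B=e^t$. For nonzero $v\in\mV_i$, let $\tp(v)$ be the largest eigenvalue of $\omega$ occurring in $v$. All eigenvalues have absolute value at most $(\omega_i,\omega)$. The lowest nonzero eigencomponent of a vector is unchanged by $U$, so
\begin{equation}\label{trivial}
h_i(a_tu)\ll B^{(\omega_i,\omega)},\qquad H(a_tu)\ll B^\kappa\qquad(u\in U(\R),\ t\ge0).
\end{equation}

\subsection{The group $N$}
Let $N=\{u(\beta,z):\beta\in L\}$, with Haar measure $du=d\beta\,dz$, where $L(\Z)=L\cap V(\Z)$ has covolume one. Conjugation by $a_{\log r}$ is the dilation $\delta_ru(\beta,z)=u(r\beta,r^2z)$. It multiplies $du$ by $r^D$. For a small constant $c>0$, the function $|u|=\max(\|\beta\|,c|z|^{1/2})$ is subadditive. So $|u'u^{-1}|$ is a right-invariant metric on $N(\R)$, for which $N(\R)$ has Hausdorff dimension $D$. If $\mB$ is the open unit ball, the ball of radius $r$ about $u$ is $\delta_r(\mB)u$.

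Let $v_-\in\Gamma v_k$ be a lowest weight vector; its weight is $-\omega$. We grade $\mV_k$ by the eigenvalues of $\omega$, shifted so that $v_-$ has degree $0$ and $v_k$ has degree $n$. Let $F(u)$ be the coefficient of $v_k$ in $uv_-$.

\begin{Lem}\label{pair}
\begin{enumerate}
\item After rescaling $\Delta$, we have $F(u(\beta,z))=\Delta(\beta)+c_1z^2$ with $c_1\neq0$.
\item If $1\ne u\in N(\C)$, then $uv_-$ has a nonzero component of degree $n$ or $n-1$.
\item If $1\ne u\in N(\C)$ and $0\neq v\in\mV_i(\C)$, then
\[
\tp(v)+\tp(uv)\ \ge\ \begin{cases}0& \text{if }F(u)\ne0,\\ -m_i&\text{if }F(u)=0.\end{cases}
\]
\end{enumerate}
\end{Lem}

\begin{proof}
(1) The function $F$ is invariant under $[M,M]$ and homogeneous of degree $n$ under the dilations. So it is a linear combination of $\Delta$ and $z^2$. A sum $\beta$ of $n$ mutually orthogonal root vectors in $V$ lies in an $\mf{sl}_2$-triple with neutral element $2\omega$. Hence $\beta^nv_-\ne0$, and $\Delta$ occurs. In cases II and III, $\mV_k=\mf g$ and $e_0^2v_-\ne0$, so $z^2$ occurs.

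(2) Suppose both components vanish for $u=u(\beta,z)$. Then for every $\beta'\in V$ the function $y\mapsto F(\exp(y\beta')u)$ vanishes to second order at $0$. Taking $\beta'=\beta$ gives $\Delta(\beta)=0$, and hence $z=0$. Taking $\beta'$ arbitrary then gives $d\Delta_\beta=0$. By Lemma \ref{smooth}, $\beta=0$.

(3) The opposite parabolic $\bar P$ preserves $\tp$ and stabilizes the line of $v_-$. Write $u=p_1wp_2$ with $p_1,p_2\in\bar P(\C)$ and $w$ a Weyl element. If $\mu$ is a weight occurring in $p_2v$, then
\[
\tp(v)+\tp(uv)=\tp(p_2v)+\tp(wp_2v)\ge(\mu,\omega+w^{-1}\omega).
\]
Also $\tp(uv_-)=-(w\omega,\omega)$. If $F(u)\ne0$, this equals $(\omega,\omega)$, so $\omega+w^{-1}\omega=0$. If $F(u)=0$, it equals $(\omega,\omega)-1$ by (2). Then $\omega+w^{-1}\omega$ is a vector of square length $2$ in the root lattice, so it is a root. Its product with a weight of $\mV_i$ is at least $-m_i$.
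\end{proof}

\subsection{Measures}
The cone $\Omega$ carries a nowhere vanishing top form over $\Z$, homogeneous of degree $\iota$. Let $\mu_\infty$ and $\mu_p$ be the associated measures, with $\mu_p$ restricted to primitive $p$-adic integral vectors. A basis of $L(\Z)$ defines linear forms $\lambda=(\lambda_1,\dots,\lambda_R)$ on $V^*$. The map $\lambda|_\Omega$ is a submersion along $\Omega_L$. Dividing the top form by $d\lambda_1\wedge\dots\wedge d\lambda_R$ gives measures $\tau_\infty$ and $\tau_p$ on $\Omega_L$, where $\tau_p$ is again restricted to primitive vectors.

For almost all $p$, the mass of $\tau_p$ is $(1-p^{-1})p^{-\dim X}|X(\mathbb F_p)|$. By the Lefschetz theorem $X$ has Betti numbers $b_1=b_3=0$ and $b_2=1$. So this mass is $1+O(p^{-2})$ by the Weil conjectures. The same holds for $\mu_p$. Hence $\mu_\fin=\prod\mu_p$ and $\tau_\fin=\prod\tau_p$ are finite measures.

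Let $\Omega_\prim$ be the set of primitive vectors of $V^*(\Z)$ lying in $\Omega$. The rational points of the flag variety $X_0$ satisfy Manin's conjecture with Peyre's constant and are equidistributed \cite{FMT}, \cite[\S6]{Pe}. On the cone this reads
\begin{equation}\label{flag}
\lim_{B\to\infty}B^{-\iota}\sum_{x\in\Omega_\prim}\varphi(x)f(x/B)=\mu_\infty(f)\,\mu_\fin(\varphi)
\end{equation}
for $f\in C_c(\Omega(\R))$ and $\varphi$ locally constant on $X_0(\widehat\Z)$.

\section{The minimal theta function}\label{sec:theta}

Consider the Eisenstein series
\[
E(g,y)=\sum_{v\in\Gamma v_1/\pm}\|gv\|^{-y},
\]
continued meromorphically in $y$. It is left $K$-invariant and right $\Gamma$-invariant, so $E(g^{-1},y)$ is an automorphic form in the usual sense. It is holomorphic at $y=3$, and $\Theta=E(\cdot,3)$ generates the minimal automorphic representation \cite{GRS,GMV}. The expansions of $\Theta$ recalled in this section are known \cite{GMV,FGKP}. We indicate the derivations in order to fix the normalizations.

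\subsection{Growth}
With $\omega_{\ell+1}=0$, put
\[
\mu_1=3\omega_1,\quad \mu_2=2\omega_2,\quad \mu_3=2\omega_3-\omega_1,\quad \mu_j=(j-3)\omega_j-(j-4)\omega_{j+1}\ \ (4\le j\le\ell).
\]
In each case $\mu_k=s\omega$.

\begin{Lem}\label{exponents}
The constant term of $\Theta$ along the Borel subgroup, evaluated at $\exp(-Y)$, is
\[
\sum_{i=1}^\ell b_ie^{\mu_i(Y)}+b\,\alpha_4(Y)e^{\mu_4(Y)},
\]
with $b_k\neq0$. For every $\eps>0$,
\[
|\Theta|\ll H_\eps:=H+h_4^{1+\eps}.
\]
\end{Lem}

\begin{proof}
Let $\zeta^*$ be the completed zeta function and put $\chi=y\omega_1-\rho$. The constant term of $E(\cdot,y)$ is
\[
\sum_w e^{(\rho+w\chi)(Y)}\prod_{\alpha>0,\ w\alpha<0}\frac{\zeta^*((\chi,\alpha))}{\zeta^*((\chi,\alpha)+1)},
\]
summed over the $w$ with $w\alpha_j>0$ for all $j\ne1$. Only roots involving $\alpha_1$ occur. At $y=3$, the factor of $\alpha_1+\alpha_3$ has a simple pole, and the factors of the two roots of height four have simple zeros. All other factors are finite and nonzero.

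Building $w$ from the simple reflections $r_i$ one at a time, we see that $w$ inverts both roots of height four unless it is one of
\[
1,\quad r_1,\quad r_3r_1,\quad r_4r_3r_1,\quad r_2r_4r_3r_1,\quad r_j\cdots r_5r_4r_3r_1\ \ (5\le j\le\ell).
\]
These give the exponents $\mu_1,\mu_3,\mu_4,\mu_4,\mu_2,\mu_j$. Only the third and fourth coefficients have poles, and the others are nonzero. The ratio of these two coefficients tends to $-1$, and their exponents differ by $(y-3)\alpha_4$. This proves the formula.

In the Siegel set, an automorphic form concentrated on the Borel subgroup is bounded by the sum of the exponentials in its constant term, each with a polynomial factor of the degree occurring there \cite[I.4.1]{MW}. For reduced $g$ we have
\[
\omega_1(Y)\ge\tfrac12\omega_3(Y)-O(1),\qquad \omega_{j+1}(Y)\ge\frac{\ell-j}{\ell-j+1}\,\omega_j(Y)-O(1)\quad(j\ge4).
\]
Since $s_j=(\ell-3)/(\ell-j+1)$ for $j\geq4$, it follows that
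\begin{equation}\label{dominate}
\mu_i(Y)\le s_i\omega_i(Y)+O(1)\qquad\text{for all }i.
\end{equation}
Finally $\|Y\|\ll1+|\omega_4(Y)|$, and Lemma \ref{reduction} gives the bound.
\end{proof}

\subsection{Fourier expansion}
Put $\nu=s-1$ and $\mathbf k(r)=r^{-\nu/2}K_{\nu/2}(2\pi r)$, which is positive for $r>0$. For nonzero $x\in V^*(\Z)$, let $\sigma_\nu(x)$ be the sum of $j^\nu$ over the positive integers $j$ dividing $x$. We write $e(y)=e^{2\pi iy}$, and $\Theta_P$ for the constant term along $P$.

\begin{Prop}\label{fourier}
There is a constant $c_0\ne0$ such that
\[
\int_0^1\Theta(a_tu(\beta,z))\,dz=\Theta_P(a_t)+c_0B^{-\kappa}\sum_{x\in\Omega\cap V^*(\Z)}\sigma_\nu(x)\,\mathbf k(\|x\|/B)\,e(\la x,\beta\ra).
\]
\end{Prop}

\begin{proof}
The left side is periodic under $V(\Z)$. We use two facts about a minimal automorphic form \cite[Theorem A]{GGKPS}; see also \cite{MS}. First, its Fourier coefficient along $U$ at a nonzero $x\in V^*$ vanishes unless $x\in\Omega$. Second, for $x$ a multiple of the root vector $e_{-\alpha_k}$, this coefficient equals the coefficient along the maximal unipotent subgroup for the same character.

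To compute the latter, take the constant term of $\Theta$ along the standard parabolic whose Levi subgroup has the single simple root $\alpha_k$. In Lemma \ref{exponents}, the root $\alpha_4$ and all the exponents are orthogonal to $\alpha_k$, except for $s\omega$ and $s\omega-\nu\alpha_k$. So on $SL_2$ we obtain a constant plus a nonzero multiple of the classical Eisenstein series with parameter $s/2$. Therefore the coefficient at $je_{-\alpha_k}$, evaluated at $\exp(-Y)$, is
\[
c_0\,e^{s\omega(Y)}\,\sigma_\nu(j)\,\mathbf k\bigl(|j|e^{\alpha_k(Y)}\bigr).
\]
The group $[M,M](\Z)$ acts transitively on $\Omega_\prim$. The Iwasawa decomposition in $M$ now gives the coefficient at every $x\in\Omega\cap V^*(\Z)$, and at $a_t$ it is the one stated.
\end{proof}

\subsection{Exponential sums}
Fix $f\in C_c^\infty(V^*(\R)\setminus\{0\})$ and define
\[
S(\beta;B)=\sum_{x\in\Omega\cap V^*(\Z)}\sigma_\nu(x)f(x/B)\,e(\la x,\beta\ra).
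\]
Let $\psi$ be the Schwartz function on $V(\R)$ with
\[
\int\psi(\beta')e(\la x,\beta'\ra)\,d\beta'=\frac{f(x)}{c_0\mathbf k(\|x\|)},
\]
and put $\Theta_f(g)=\int\psi(\beta')\,\Theta(u(\beta',0)g)\,d\beta'$.

\begin{Cor}\label{sum}
We have $|\Theta_f|\ll H_\eps$ and
\[
S(\beta;B)=B^\kappa\int_0^1\Theta_f(a_tu(\beta,z))\,dz .
\]
\end{Cor}

\begin{proof}
Left multiplication by $u(\beta',0)$ changes each $h_i$ by at most a factor polynomial in $\|\beta'\|$. This gives the bound. For the identity, use $u(\beta',0)a_t=a_tu(\beta'/B,0)$ and Proposition \ref{fourier}. The constant term drops out because $\int\psi=0$.
\end{proof}

\section{A moment of the height}\label{sec:moment}

Put $\vartheta=D/\kappa$. The aim of this section is the following bound.

\begin{Thm}\label{moment}
For every $\eps>0$, all $t\ge0$ and all $g\in G(\R)$,
\[
\int_\mB H(a_tug)^\vartheta\,du\ll_\eps e^{\eps t}H(g)^\vartheta .
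\]
\end{Thm}

We first bound the dimension of the set of $u$ for which a given vector contracts. A covering argument turns this into an integral estimate that is uniform in the vector. The method of \cite{EMM,EM} then passes from vectors to lattices.

\begin{Lem}\label{dimension}
Let $0\neq v\in\mV_i(\R)$ and $Z_e=\{u\in N(\R):\tp(uv)=-e\}$. If $Z_e$ is nonempty, its Hausdorff dimension is at most $D-\vartheta s_ie$.
\end{Lem}

\begin{proof}
This is clear for $e\le0$. If $Z_e$ is a single point, it follows from $s_ie\le s_i(\omega_i,\omega)\le\kappa$. So assume that $e>0$ and that $Z_e$ has at least two points.

Apply Lemma \ref{pair}(3) to the vector $uv$ and the element $u'u^{-1}$, for distinct $u,u'\in Z_e$. We get $2e\le m_i$ and
\begin{equation}\label{secant}
F(u'u^{-1})=0\qquad(u,u'\in Z_e).
\end{equation}
By \eqref{table}, $\vartheta s_ie\le D/2$. It therefore suffices to show that $Z_e$ has dimension at most $R/2$.

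On the zero set of $F$ we have $|z|\ll\|\beta\|^2$. So by \eqref{secant}, the map $u\mapsto\beta(u)$ is bi-Lipschitz from $Z_e$ onto a semialgebraic subset of $L(\R)$. Let $d$ be the dimension of this subset. The set $Z_e$ contains a $d$-dimensional analytic manifold on which $\beta$ is an immersion. Take an analytic curve $y\mapsto u_y$ in that manifold, and let $\dot\beta$ be the derivative of $\beta(u_y)$ at $0$. Write
\[
u_yu_{-y}^{-1}=u(b(y),z(y)).
\]
Both $b$ and $z$ are odd functions of $y$, and $\Delta(b(y))=2^n\Delta(\dot\beta)y^n+O(y^{n+1})$. In case I, \eqref{secant} says that $\Delta(b(y))=0$. In cases II and III it says that $\Delta(b(y))=-c_1z(y)^2$, and the square of an odd function cannot vanish to order exactly $4$. In all cases $\Delta(\dot\beta)=0$.

Thus $\Delta$ vanishes on a $d$-dimensional subspace of $L$. If $d>R/2$, the $R-d$ partial derivatives of $\Delta|_L$ in complementary directions have a common nonzero complex zero on that subspace. This contradicts Lemma \ref{smooth}.
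\end{proof}

\begin{Prop}\label{local}
Let $\sigma=\vartheta s_i$. For every $\eps>0$, all $t\ge0$ and all nonzero $v\in\mV_i(\R)$,
\[
\int_\mB\|a_tuv\|^{-\sigma}du\ll_\eps e^{\eps t}\|v\|^{-\sigma}.
\]
\end{Prop}

\begin{proof}
Fix a unit vector $v$. Define the \emph{cost} of the ball with centre $u$ and radius $r=e^{-t'}<1$ to be
\[
r^{D+\eps}\|a_{t'}uv\|^{-\sigma}.
\]
Let $Z_{e,j}\subset Z_e$ be the set where the top eigencomponent of $uv$ has norm at least $1/j$. A ball centred in $Z_{e,j}$ costs at most $j^\sigma r^{D-\sigma e+\eps}$. By Lemma \ref{dimension}, $Z_{e,j}$ can be covered by balls of arbitrarily small total cost. Countably many sets $Z_{e,j}$ cover $N(\R)$. So the compact closure of $\mB$ has a finite cover by open balls of total cost less than $1$.

The cost of this cover depends continuously on $v$. By compactness of the unit sphere, there are finitely many finite covers such that, for each unit vector, one of them has total cost less than $1$. Let all their radii lie in $[e^{-t_2},e^{-t_1}]$, where $t_1>0$. Put
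\[
I(t)=e^{-\eps t}\sup_{\|v\|=1}\int_\mB\|a_tuv\|^{-\sigma}du .
\]
For $t\ge t_2$ and a ball of one of the covers, with centre $u_1$ and radius $r=e^{-t'}$, we have
\begin{align*}
\int_{\delta_r(\mB)u_1}\|a_tuv\|^{-\sigma}du&=r^D\int_\mB\|a_{t-t'}u\,a_{t'}u_1v\|^{-\sigma}du\\
&\le e^{\eps t}I(t-t')\cdot r^{D+\eps}\|a_{t'}u_1v\|^{-\sigma}.
\end{align*}
Summing over the cover chosen for $v$ gives $I(t)\le\sup_{0\le t''\le t-t_1}I(t'')$. Since $I$ is bounded on $[0,t_2]$, it is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moment}]
Let $\mB'$ be the ball of radius $2$. It is covered by finitely many translates of $\mB$, so Proposition \ref{local} also holds for $\mB'$. Put $\phi_i=h_i^{\vartheta s_i}$ and fix $T>0$. We may take $g$ reduced. Treating $\pm v_i$ by Proposition \ref{local} and all other vectors by Lemma \ref{reduction}, we obtain
\[
\int_{\mB'}\phi_i(a_Tug)\,du\le Ce^{\eps T}\phi_i(g)+C_T\prod_{j\sim i}\phi_j(g)^{s_i/2s_j},
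\]
with $C$ independent of $T$.

For $0<\xi<1$ put
\[
\Phi=1+\sum_i\xi^{s_i(\omega_i,\rho)}\phi_i .
\]
We have $(\omega_i,\rho)-\frac12\sum_{j\sim i}(\omega_j,\rho)=\frac12$. Together with the last inequality in \eqref{table} and $\Phi\ge1$, this gives
\[
\xi^{s_i(\omega_i,\rho)}\prod_{j\sim i}\phi_j^{s_i/2s_j}\le\xi^{s_i/2}\,\Phi .
\]
Choosing $\xi$ small in terms of $T$, we get
\begin{equation}\label{margulis}
\int_{\mB'}\Phi(a_Tug)\,du\le C'e^{\eps T}\Phi(g),
\end{equation}
with $C'$ independent of $T$.

Let $J(t)=\sup_g\Phi(g)^{-1}\int_\mB\Phi(a_tug)\,du$. For $u'\in\mB$ we have $a_tu'a_T=a_{t+T}\delta_{e^{-T}}(u')$ and $\delta_{e^{-T}}(u')\mB'\supset\mB$. Hence
\[
\operatorname{vol}(\mB)\int_\mB\Phi(a_{t+T}ug)\,du\le\int_{\mB'}\int_\mB\Phi(a_tu'a_Tug)\,du'\,du .
\]
By \eqref{margulis}, $J(t+T)\le C'\operatorname{vol}(\mB)^{-1}e^{\eps T}J(t)$. Take $T$ so large that $C'\operatorname{vol}(\mB)^{-1}\le e^{\eps T}$. Since $J$ is bounded on $[0,T]$, we get $J(t)\ll e^{2\eps t}$. Finally $\Phi\asymp_\eps H^\vartheta$, because $H\gg1$.
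\end{proof}

\section{Main Theorem}\label{sec:main}

In this section and the next we assume $D<\kappa$. For $f\in C_c^\infty(V^*(\R)\setminus\{0\})$ and $\varphi$ locally constant on $X_0(\widehat\Z)$, put
\[
\mathcal C(B)=\sum_{x\in\Omega_\prim\cap L^\perp}\varphi(x)f(x/B).
\]

\begin{Thm}\label{main}
Let $X$ be a smooth linear section of $X_0$ over $\Q$, of codimension $R\le5$, $R\le3$, $R\le7$ in cases I, II, III respectively. Then
\[
\lim_{B\to\infty}B^{R-\iota}\,\mathcal C(B)=\tau_\infty(f)\,\tau_\fin(\varphi).
\]
\end{Thm}

Let $\bT=L(\R)/L(\Z)$. For a positive integer $T$ define the major arcs
\[
\mf M(T,B)=\Bigl\{r+\beta/B:\ r\in\tfrac1{T!}L(\Z),\ \beta\in L(\R),\ \|\beta\|\le T\Bigr\}\subset\bT .
\]
We deduce the theorem from the next proposition, which is proved afterwards.

\begin{Prop}\label{minor}
Fix $\beta_0\in V(\Q)$. For all $B>0$,
\[
\int_\bT|S(\beta+\beta_0;B)|\,d\beta\ll B^{\iota-R}.
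\]
Moreover
\[
\lim_{T\to\infty}\limsup_{B\to\infty}B^{R-\iota}\int_{\bT\setminus\mf M(T,B)}|S(\beta+\beta_0;B)|\,d\beta=0 .
\]
\end{Prop}

\begin{proof}[Proof of Theorem \ref{main}]
\leavevmode
\begin{enumerate}
\item Multiplying $f$ by a cutoff equal to $1$ on $\Omega_L(\R)\cap\operatorname{supp}f$ changes neither side. So we may assume that $\lambda|_\Omega$ is a submersion on the support of $f$. By orthogonality,
\[
\mathcal C(B)=\int_\bT S^\flat(\beta)\,d\beta,\qquad S^\flat(\beta)=\sum_{x\in\Omega_\prim}\varphi(x)f(x/B)e(\la x,\beta\ra).
\]

\item On $\Omega_\prim$ we can write $\varphi(x)=\sum\hat\varphi(\beta_0)e(\la x,\beta_0\ra)$, with $\beta_0$ running over a finite subgroup of $V(\Q)/V(\Z)$. Let $c(j)$ be the Dirichlet inverse of $\sigma_\nu(j)$, so that $c(j)\ll j^\nu$. Then
\begin{equation}\label{mobius}
S^\flat(\beta)=\sum_{\beta_0}\hat\varphi(\beta_0)\sum_{j\ge1}c(j)\,S(j\beta+j\beta_0;B/j).
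\end{equation}
Multiplication by $j$ preserves the measure on $\bT$. By Proposition \ref{minor}, the $j$-th term has $L^1$-norm $O(j^\nu(B/j)^{\iota-R})$. This is summable, since $\iota-R>\kappa\ge\nu+2$. For $j<T$, if $\beta\notin\mf M(T,B)$ then $j\beta\notin\mf M(T-j,B/j)$. The second part of Proposition \ref{minor} and dominated convergence now give
\[
\lim_{T\to\infty}\limsup_{B\to\infty}B^{R-\iota}\int_{\bT\setminus\mf M(T,B)}|S^\flat(\beta)|\,d\beta=0 .
\]

\item Fix $T$ and put $m=T!$. For large $B$ the major arcs are disjoint. Summing over their centres,
\[
\int_{\mf M(T,B)}S^\flat=\frac{m^R}{B^{R}}\sum_{\substack{x\in\Omega_\prim\\ \lambda(x)\equiv0\bmod m}}\varphi(x)f(x/B)\int_{\|\beta\|\le T}e(\la x/B,\beta\ra)\,d\beta .
\]
The congruence defines a locally constant function on $X_0(\widehat\Z)$. So by \eqref{flag}, $B^{R-\iota}$ times this expression tends to $\mf S_T\mf J_T$, where
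\begin{align*}
\mf S_T&=m^R\int_{\lambda(x)\equiv0\bmod m}\varphi\,d\mu_\fin,\\
\mf J_T&=\int_{\|\beta\|\le T}\int_{\Omega(\R)}f(x)e(\la x,\beta\ra)\,d\mu_\infty(x)\,d\beta .
\end{align*}

\item The pushforward of $f\mu_\infty$ under $\lambda$ has a smooth density of compact support, whose value at $0$ is $\tau_\infty(f)$. So $\mf J_T\to\tau_\infty(f)$ by Fourier inversion.

By linearity we may assume that $\varphi$ is a product of local functions. Then $\mf S_T$ is an Euler product, and each factor tends to the corresponding factor of $\tau_\fin(\varphi)$. Outside a fixed finite set of primes, the factor at $p\le T$ equals the mass of $\tau_p$, by Hensel's lemma. The factor at $p>T$ is the mass of $\mu_p$. Both masses are $1+O(p^{-2})$, so $\mf S_T\to\tau_\fin(\varphi)$. Together with steps (2) and (3), this proves the theorem. \qedhere
\end{enumerate}
\end{proof}

It remains to prove Proposition \ref{minor}. Put $u_0=u(\beta_0,0)$ and $\Lambda=N(\R)\cap u_0\Gamma u_0^{-1}$. The lattice $\Lambda$ projects onto $L(\Z)$ with kernel $\exp(\Z e_0)$.

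For $\varrho\in N(\Q)$, let $d(\varrho)$ be the positive integer for which
\[
v_\varrho=d(\varrho)\,u_0^{-1}\varrho\, v_-
\]
is primitive. Then $d$ is left $\Lambda$-invariant. Also $v_\varrho\in\pm\Gamma v_k$, because $\Gamma$ acts transitively on $(G/P)(\Q)$. Fix $0<\eta\le1$ and put
\begin{align*}
\mE&=\{u\in N(\R):H(a_tuu_0)>B^{\kappa-\eta}\},\\
\mE_\varrho&=\{u\in N(\R):d(\varrho)\|\delta_B(u\varrho)v_-\|<B^{\eta/s}\}.
\end{align*}

\begin{Lem}\label{large}
For large $B$, the set $\mE$ is the disjoint union of the sets $\mE_\varrho$. On $\mE_\varrho$,
\[
H(a_tuu_0)=\|a_tuu_0v_\varrho\|^{-s}=B^\kappa d(\varrho)^{-s}\|\delta_B(u\varrho)v_-\|^{-s}.
\]
\end{Lem}

\begin{proof}
The second equality is an identity, and it shows that $\mE_\varrho\subset\mE$. Let $u\in\mE$. By \eqref{table} and \eqref{trivial}, the maximum defining $H$ is attained at $i=k$. So there is $v\in\Gamma v_k$ with
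\begin{equation}\label{short}
\|a_tuu_0v\|<B^{-(\omega,\omega)+\eta/s}.
\end{equation}
The node $k$ has a single neighbour $k'$, and $(\omega_{k'},\omega)=2(\omega,\omega)-1$. By Lemma \ref{reduction} and \eqref{trivial}, all vectors of $a_tuu_0\Gamma v_k$ except one pair have norm $\gg B^{-(\omega,\omega)+1/2}$. Since $\eta/s\le1/3$, the vector $v$ is unique up to sign. It remains to show that $\pm v=v_\varrho$ for some $\varrho\in N(\Q)$.

The lowest nonzero graded component of $v$ is integral and is unchanged by $uu_0$. By \eqref{short} it has degree $0$. So the line of $v$ lies in the open $U$-orbit, and $\pm v=d\,u_0^{-1}\varrho v_-$ with $\varrho\in U(\Q)$ and $d$ a positive integer. The map $\beta\mapsto\beta v_-$ is injective on $V$. Integrality of the degree one component of $v$ therefore shows that $\beta(\varrho)$ has denominator $O(d)$. The degree one component in \eqref{short} gives
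\[
\|\beta(u)+\beta(\varrho)\|\ll d^{-1}B^{\eta/s-1}.
\]
A rational point with denominator $O(d)$ outside $L$ has distance $\gg d^{-1}$ from $L(\R)$. Hence $\beta(\varrho)\in L$ for large $B$.
\end{proof}

\begin{Lem}\label{convergence}
For $s'>s-\frac13$,
\[
\sum_{\varrho\in\Lambda\backslash N(\Q)}d(\varrho)^{-s'}<\infty,\qquad\int_{N(\R)}\|uv_-\|^{-s'}du<\infty .
\]
\end{Lem}

\begin{proof}
In the three cases $(n-1)s=8,9,15$ and $D\le5,5,9$. Hence $(n-1)s'>D+2$.

The coordinates of $uv_-$ in degrees $n-1$ and $n$ are polynomials on $N$, homogeneous of these degrees under the dilations. By Lemma \ref{pair}(2), their only common complex zero is $u=1$. Therefore $\|uv_-\|\gg(1+|u|)^{n-1}$, and the integral converges.

For $\varrho=u(\beta,z)\in N(\Q)$ put $q_p=\max(1,\|\beta\|_p,|z|_p^{1/2})$ and $q=\prod_pq_p$. By the Nullstellensatz and homogeneity, there is a fixed nonzero integer $E$ such that $\|\varrho v_-\|_p\ge|E|_p\,q_p^{n-1}$ for all $p$. Hence $d(\varrho)\gg q^{n-1}$. The number $q^2$ is an integer, and a bounded subset of $N(\R)$ contains $O(q^D)$ rational points with a given value of $q$. So the sum is
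\[
\ll\sum_{q^2\in\Z_{>0}}q^{D-(n-1)s'}<\infty .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{minor}]
The sum $S$ is bounded for bounded $B$ and vanishes for small $B$. So we may take $B$ large. By Corollary \ref{sum},
\[
\int_\bT|S(\beta+\beta_0;B)|\,d\beta\ll B^\kappa\int_{N(\R)/\Lambda}H_\eps(a_tuu_0)\,du .
\]
The same holds when $\beta$ and $\beta(u)$ are restricted to a subset of $\bT$.

By \eqref{trivial}, $H_\eps\ll B^{\kappa\eps}H$. Outside $\mE$ this gives $H_\eps\ll B^{\kappa\eps+(\kappa-\eta)(1-\vartheta)}H^\vartheta$. The quotient $N(\R)/\Lambda$ is compact, and $1-\vartheta\ge1/10$. So for small $\eps$, Theorem \ref{moment} gives
\begin{equation}\label{outside}
\int_{(N(\R)\setminus\mE)/\Lambda}H_\eps(a_tuu_0)\,du\ll B^{\kappa-D-\eta/20}.
\end{equation}

On $\mE$ we have $h_4^{1+\eps}\ll B^{\kappa-1}\le H$ for small $\eps$, by \eqref{table} and \eqref{trivial}. We apply Lemma \ref{large}, unfold, and substitute $u'=\delta_B(u\varrho)$. This yields
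\begin{equation}\label{inside}
\int_{\mE/\Lambda}H_\eps(a_tuu_0)\,du\ll B^{\kappa-D}\sum_{\varrho\in\Lambda\backslash N(\Q)}d(\varrho)^{-s}\int_{N(\R)}\|u'v_-\|^{-s}du' .
\end{equation}
By Lemma \ref{convergence} and \eqref{numerology}, the first assertion follows.

If $\beta(u)\notin\mf M(T,B)$, then either $T!\,\beta(\varrho)\notin L(\Z)$ or $\|\beta(u')\|>T$. The corresponding part of the convergent sum and integral in \eqref{inside} does not depend on $B$, and it tends to $0$ as $T\to\infty$. With \eqref{outside}, this proves the second assertion.
\end{proof}

\begin{Cor}\label{manin}
Let $X$ be as in Theorem \ref{main}. Choose any norm on $V^*(\R)$, and let the height of a rational point be the norm of its primitive representative. The number of points of $X(\Q)$ of height at most $B$ is $(c+o(1))B^{\iota-R}$, where
\[
c=\tfrac12\,\tau_\infty(\{\|x\|\le1\})\,\tau_\fin(1)
\]
is Peyre's constant. If $X(\A)\ne\emptyset$, then $c>0$ and the rational points are equidistributed in $X(\A)$.
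\end{Cor}

\begin{proof}
Theorem \ref{main} and a dyadic decomposition show that there are $O(B^{\iota-R})$ points of height at most $B$. We may therefore approximate the indicator function of the unit ball, or of a sector in it with negligible boundary, by functions $f$ vanishing near $0$. This gives the asymptotic formula and the equidistribution.

By the Lefschetz theorem and adjunction, $\operatorname{Pic}X_{\bar\Q}$ is generated by $\mO(1)$, the anticanonical bundle is $\mO(\iota-R)$, and the Brauer group of $X$ is constant. So $\Omega_L$ is the universal torsor of $X$. Our measures then give Peyre's constant and Tamagawa measure, exactly as for $X_0$ in \eqref{flag}; see \cite[\S5]{Pe} and \cite{Sal}.
\end{proof}

\section{The error term}\label{sec:error}

The constant term $\Theta_P$ is the sum of a character of $M$ and a smaller term. This is the global counterpart of the splitting of germs at the vertex in \cite{GG}. It gives the value of $\Theta$ on $\mE$, and hence a power saving.

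\begin{Thm}\label{error}
There is an absolute constant $\delta>0$ such that, in Theorem \ref{main},
\[
\mathcal C(B)=\tau_\infty(f)\,\tau_\fin(\varphi)\,B^{\iota-R}+O(B^{\iota-R-\delta}).
\]
\end{Thm}

\begin{proof}
By \eqref{mobius}, it suffices to show for each $\beta_0$ that
\[
\int_\bT S(\beta+\beta_0;B)\,d\beta=B^\kappa\int_{N(\R)/\Lambda}\Theta_f(a_tuu_0)\,du
\]
is a constant times $B^{\iota-R}$, up to $O(B^{\iota-R-\delta})$. The resulting constant for $\mathcal C(B)$ is then identified by Theorem \ref{main}. By \eqref{outside} we may restrict the integral to $\mE$. We take $\eta$ to be a small absolute constant.

For reduced $g$ and every $A>0$,
\begin{equation}\label{cusp}
\Theta(g)=b_k\|gv_k\|^{-s}+O\Bigl((1+\|Y\|)\max_{i\ne k}e^{s_i\omega_i(Y)}\Bigr)+O_A\bigl(e^{C\|Y\|-A\alpha_k(Y)}\bigr),
\end{equation}
with $C$ independent of $A$. Indeed, the last term bounds $\Theta-\Theta_P$ by \cite[I.2.10]{MW}. The function $\Theta_P(g)-b_k\|gv_k\|^{-s}$ is an automorphic form on $M$ whose exponents are the $\mu_i$ with $i\ne k$. It is bounded by the middle term, by \cite[I.4.1]{MW} and \eqref{dominate}.

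Let $u\in\mE_\varrho$ and $\|\beta'\|\le B^\eta$, and put $g=u(\beta',0)a_tuu_0$. The factor $u(\beta',0)$ changes norms by at most $B^{O(\eta)}$. So the reduced representative of $g$ satisfies $\|Y\|\ll t$ and
\[
\omega_i(Y)\le\bigl((\omega_i,\omega)+O(\eta)\bigr)t,\qquad \omega(Y)\ge\bigl((\omega,\omega)-O(\eta)\bigr)t .
\]
Hence $\alpha_k(Y)\ge t/2$. As in Lemma \ref{large}, the vector $v_k$ for the reduced representative corresponds to $\pm v_\varrho$. By \eqref{cusp} and \eqref{table},
\[
\Theta(g)=b_k\|gv_\varrho\|^{-s}+O(B^{\kappa-1}).
\]
Since $\psi$ is a Schwartz function, the range $\|\beta'\|>B^\eta$ is negligible. Thus on $\mE_\varrho$,
\[
\Theta_f(a_tuu_0)=B^\kappa d(\varrho)^{-s}\,\Xi(\delta_B(u\varrho))+O(B^{\kappa-1}),
\]
where
\[
\Xi(u')=b_k\int\psi(\beta')\|u(\beta',0)u'v_-\|^{-s}d\beta'\ll\|u'v_-\|^{-s}.
\]
By Theorem \ref{moment}, $\mE/\Lambda$ has measure $O(B^{-D+\eta})$. Therefore
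\[
\int_{\mE/\Lambda}\Theta_f(a_tuu_0)\,du=B^{\kappa-D}\Bigl(\sum_{\varrho\in\Lambda\backslash N(\Q)}d(\varrho)^{-s}\int\Xi(u')\,du'+O(B^{\eta-1})\Bigr),
\]
where the inner integral is over $d(\varrho)\|u'v_-\|<B^{\eta/s}$. By Lemma \ref{convergence} with $s'=s-\frac14$, removing this restriction changes the bracket by $O(B^{-\eta/4s})$. The completed sum does not depend on $B$, which finishes the proof.
\end{proof}

\section{The critical codimension}\label{sec:critical}

When $D=\kappa$ the minor arcs no longer save a power of $B$, but the moment bound still gives the expected exponent.

\begin{Thm}
Let $X$ be a smooth linear section over $\Q$ of codimension $R=6$, $4$, $8$ in cases I, II, III respectively. For every $\eps>0$, $X$ has $O(B^{\iota-R+\eps})$ rational points of height at most $B$.
\end{Thm}

\begin{proof}
Here $\vartheta=1$ and $\iota-R=\kappa$. Take $f\ge0$ with $f\geq1$ on the shell $1\le\|x\|\le2$. The number of primitive points of $\Omega_L$ with $B\le\|x\|\le2B$ is at most $\int_\bT S(\beta;B)\,d\beta$. By Corollary \ref{sum}, \eqref{trivial} and Theorem \ref{moment}, this is $O(B^{\kappa+\eps})$. Now sum dyadically.
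\end{proof}

For the Cayley plane, the range in Theorem \ref{main} cannot be enlarged.

\begin{Prop}
In case I there are smooth sections of codimension $6$ for which the conclusion of Theorem \ref{main} is false.
\end{Prop}

\begin{proof}
Under $SL_2\times SL_6\to[M,M]$, the space $V$ is the sum of $\wedge^2\Q^6$ and a tensor product of spaces of dimensions $2$ and $6$. The form $\Delta$ restricts to the Pfaffian on the first summand. The annihilator of that summand in $V^*$ is again such a tensor product, and its nonzero decomposable tensors lie in $\Omega$.

The singular locus of the Pfaffian has codimension $6$. By Bertini's theorem and Lemma \ref{smooth}, a general rational $L\subset\wedge^2\Q^6$ of dimension $6$ gives a smooth section. This section contains $\bP^1\times\bP^5$. So $\Omega_L\cup\{0\}$ contains a rational linear space $W$ of dimension $6=\iota-R$.

Take $\varphi=1$, and let $f\ge0$ equal $1$ on a fixed shell in $W(\R)$. Then $\mathcal C(B)\gg B^6$, with a constant independent of $f$. But $W(\R)$ has $\tau_\infty$-measure zero, so $\tau_\infty(f)$ can be made arbitrarily small.
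\end{proof}

This does not contradict Manin's conjecture, which allows one to remove $\bP^1\times\bP^5$. We do not prove the asymptotic formula for the complement.

\end{document}
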